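# List Labeling with High-Probability Guarantees for Every Update

Claude

*Autonomous unpublished manuscript*

## Abstract

List labeling asks us to keep up to $n$ keys sorted in an array of $(1+\varepsilon)n$ slots while moving few keys per update. For constant $\varepsilon$, randomization has reduced the amortized expected cost to nearly $\log n$. The best bound that holds for each update with high probability has remained Willard's $O(\log^2 n)$.

We give an algorithm in which each insertion or deletion costs $O(\log n\,(\log\log n)^6)$ with high probability. We also determine the price of smaller failure probabilities. If $(\log\log n)^6\le\log\ln(1/p)\le\log n$, the best cost that can be guaranteed for each update with probability $1-p$ is $\Theta(\log n\cdot\log\log(1/p))$. The algorithm builds on the restart technique of Komm, Královič, Královič and Mömke.

## 1. Introduction

A list-labeling algorithm maintains at most $n$ keys with distinct, order-preserving labels in $\{1,\dots,m\}$, where $m=\lceil(1+\varepsilon)n\rceil$ and $0<\varepsilon\le1$. The set starts empty. Each update inserts or deletes a key at a given rank. Its *cost* is the number of keys that receive a new label, including an inserted key. The update sequence is fixed in advance, so the adversary is oblivious. Throughout, $\log$ is to base 2 and $n$ exceeds a suitable constant.

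### Previous results

For constant $\varepsilon$, the main upper bounds are as follows.

| Source | Cost | Guarantee |
|---|---|---|
| Itai, Konheim, Rodeh [1] | $O(\log^2 n)$ | amortized |
| Willard [2] | $O(\log^2 n)$ | worst case |
| Bender et al. [3] | $O(\log^{3/2}n)$ | expected, for each update |
| Bender et al. [4] | $O(\log n(\log\log n)^3)$ | amortized expected |
| **This paper** | $O(\log n(\log\log n)^6)$ | **high probability, for each update** |

Bulánek, Koucký and Saks proved lower bounds of $\Omega(\log^2n)$ for deterministic algorithms [6] and $\Omega(\log n)$ for randomized algorithms [7].

Bender, Conway, Farach-Colton, Komlós and Kuszmaul [5] observe that the algorithm of [3] has "almost pessimal" tails, which makes deamortization difficult. They show how to combine a good amortized expected bound with an $O(\log^2n)$ worst-case bound. To my knowledge, it has remained open whether every update can cost $o(\log^2n)$ with high probability.

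### New results

**Theorem 1.** For every $\lambda\ge2$ there is a list-labeling algorithm such that, on any fixed update sequence, each update costs
$$O\!\left(\varepsilon^{-1}\log n\,\big((\log\log n)^6+\log\lambda\big)\right)$$
with probability at least $1-e^{-\lambda}$. Moreover, each update always costs $O(\varepsilon^{-1}\log^2n)$.

Take $\lambda=\log^2n$. Then, with probability $1-n^{-\omega(1)}$, every update in a sequence of polynomial length costs $O(\varepsilon^{-1}\log n(\log\log n)^6)$. The same bound holds for the expected cost of each individual update, which improves on [3].

**Theorem 2.** Let $(\varepsilon^{-1}\log n)^{2000}\le\lambda\le n$. Suppose that, on every fixed insertion-only sequence, each update of a randomized algorithm costs at most $T$ with probability at least $1-e^{-\lambda}$. Then
$$T=\Omega(\varepsilon^{-1}\log n\log\lambda).$$

In the range of Theorem 2, the two bounds match in all three parameters whenever $\log\lambda\ge(\log\log n)^6$.

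For constant $\varepsilon$ and inverse-polynomial failure probability, a factor $(\log\log n)^6$ remains between Theorem 1 and the lower bound of [7]. We count relabelings only. We do not optimize computation time or bound the gaps between consecutive keys.

### Ideas and credit

Komm, Královič, Královič and Mömke [8] turn expected competitive ratios into high-probability ones. If changing state has bounded cost, an algorithm can be restarted with fresh randomness. Its run then splits into bounded pieces whose sum concentrates. This controls the total cost of a long run, but not the cost of one request.

We apply their idea to the number of *refused* requests. Free space is treated as a commodity that must be delivered to each new key. A *lane* delivers it across many scales by following a periodically restarted amortized algorithm. A lane does a bounded amount of work per request and refuses requests while it is behind. Restarts make the number of refusals concentrate, so a small reservoir can absorb them. Each insertion then performs a binary search over the $O(\log n)$ scales and consults only $O(\log\log n)$ lanes.

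Letting a simulated algorithm run ahead of the physical layout, while preventing its randomness from affecting its own input, is an idea from [5]. We also use the standard techniques of weight-balanced splitting and global rebuilding. The lower bound zooms into dense regions, as in [6] and the earlier work of Dietz, Seiferas and Zhang discussed there.

## 2. Two cited results

**Fact A** (the See-Saw algorithm [4]). There is $\kappa=O((\log\log n)^3)$, with $\kappa\ge1$, such that the following holds for every $2\le K\le n$. Some randomized online algorithm handles any fixed sequence of at most $K$ insertions into $2K$ initially empty slots with expected total cost at most $\kappa K\log K$.

We use this only as a black box. For any $\kappa$ with this property, our proof gives the high-probability bound of Theorem 1 with $\kappa(\log\log n)^3$ in place of $(\log\log n)^6$.

**Fact B** ([6], Lemma 3(1) of the arXiv version, for density at least $1/2$). There are constants $c_0,k_0>0$ such that the following holds. Let $k_0\le k\le G$ and $G+k\le m'$. Suppose $\gamma=1-G/m'$ satisfies $k^{-1/5}<\gamma\le1/2$. Consider a deterministic algorithm that starts with $G$ keys placed as it likes in $m'$ slots. Then some sequence of $k$ insertions, each between two existing keys, costs at least $c_0k\log^2k/\gamma$ in total.

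## 3. Mass and moves

The *items* are the keys inserted so far, some dummies, and a smallest sentinel $\bot$. A key is *live* until it is deleted. In the item order, a new key is placed immediately after its live predecessor, or after $\bot$ if it has none.

An *account* is a nonnegative function $f$ on the items. We call its values *mass* and write $F(z)=\sum_{z'\le z}f(z')$ for its cumulative function. We maintain accounts of total mass $m$. One of them, the *base account*, has mass 1 at each live key. The label of a live key $x$ is
$$\Big\lfloor\sum_{\text{accounts}}F(x)\Big\rfloor .$$
These labels lie in $\{1,\dots,m\}$ and are strictly increasing.

A *list* is a set of items containing $\bot$ and all live keys. We use two operations.

- A *hand-over* transfers mass between accounts at a single item. It changes no label.
- A *move* shifts any amount of one account's mass between two consecutive items of a list. It changes the cumulative function at one list item, so it changes at most one label.

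An update that uses $j$ moves therefore costs at most $j+1$.

Let $f$ be an account on a list. A *target* for $f$ is a nonnegative function $f^*$ on that list with the same total mass. Their *distance* is the number of list items $z$ with $F(z)\ne F^*(z)$.

**Lemma 3.**

1. If the distance is positive, one move decreases it by one.
2. If $f$ and $f^*$ are supported in an interval $I$ of the list, their distance is less than $|I|$, and these moves keep $f$ supported in $I$.
3. Changing $f$ and $f^*$ by the same amount at the same item preserves their distance.
4. Inserting a massless item increases the distance by at most one, and only if $F\ne F^*$ at its predecessor.

*Proof.* Suppose $F(z)<F^*(z)$ for some $z$, and take the last such item. Since the totals agree, $z$ has a successor $z'$, and $F(z')\ge F^*(z')\ge F^*(z)$. So we can shift $F^*(z)-F(z)$ from $z'$ to $z$.

Otherwise, take the first $z$ with $F(z)>F^*(z)$. The mass of $f$ strictly before $z$ is at most $F^*(z)$. So we can shift $F(z)-F^*(z)$ from $z$ to its successor. This proves (1).

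For (2), the cumulative functions agree before $I$ and from the last item of $I$ onward. Statements (3) and (4) follow from the definition. ∎

By "make $j$ moves toward the target" we mean applying (1) $j$ times, stopping early if the distance reaches zero.

## 4. A delivery system

A *system* delivers mass to new keys during a period of $P=\lfloor\varepsilon n/100\rfloor$ updates. It is created up to $P$ updates before that period begins. Section 6 explains how successive systems are set up and removed.

### 4.1 Parameters

For a sufficiently large constant $C$, put
$$\Lambda=\lceil\log n\rceil,\qquad H=\lceil\log\Lambda\rceil,\qquad \sigma=\lceil C\varepsilon^{-1}\Lambda H\rceil,\qquad g=\lceil\log(\lambda+3\ln n)\rceil\ge2.$$
If $n\le\sigma$, relabeling every key at every update proves Theorem 1. So assume $n>\sigma$. Let $s_\ell=\sigma4^\ell$, and let $L$ be the least integer with $s_L\ge n$. Then $1\le L\le\Lambda$ and $s_L<4n$.

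Form a binary *search tree* of intervals with root $[0,L]$. A node $[a,b]$ with $b-a\ge2$ has midpoint $c=\lfloor(a+b)/2\rfloor$ and children $[a,c]$ and $[c,b]$. We call it *node $c$* and put $r_c=c-a$.

Intervals at depth $d$ have length $\lfloor L/2^d\rfloor$ or $\lceil L/2^d\rceil$. Hence, if node $c$ has depth $d$,
$$d\le H-1,\qquad \frac{L}{6\cdot2^d}\le r_c\le\frac{L}{2^d}.\tag{1}$$
Call $c$ *long* if $r_c>g$, and *short* otherwise. For $0\le\ell<L$, define
$$\omega_\ell=1+\sum_{\substack{c\text{ long}\\ c-g\le\ell<c}}\left\lceil\sqrt{r_c/g}\right\rceil .$$
There are at most $2^d$ nodes at depth $d$, so (1) gives
$$\sum_c r_c\le LH,\qquad \sum_\ell\omega_\ell\le L+2\sum_{d:\,2^d<L/g}\sqrt{gL2^d}=O(L).\tag{2}$$

### 4.2 Blocks

Initially, the system's list consists of $\bot$, the live keys, and enough dummies at the end to make $2s_L$ items. New keys are added to the list. Deleted keys remain in it.

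For each level $0\le\ell\le L$, the list is partitioned into intervals called *blocks*, initially of size $2s_\ell$. A block's *children* are the blocks one level below that it contains. Its *port* is its first item. A new key joins the blocks of its predecessor.

When a level-$\ell$ block reaches size $6s_\ell$, we *plan* a cut that leaves between $2s_\ell$ and $4s_\ell$ items on each side. For $\ell>0$, the cut must be a boundary between children. Such a boundary exists because, inductively, children have size at most $7s_{\ell-1}<2s_\ell$. We take the leftmost admissible cut.

When the block reaches size $7s_\ell$, it dies and its two planned halves are born. These rules have the following consequences.

- The partitions stay nested, and a port remains a port forever.
- Level-$\ell$ blocks have size between $2s_\ell$ and $7s_\ell$, and at most $5s_\ell$ at birth.
- The blocks depend only on the update sequence.
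- The single level-$L$ block, whose port is $\bot$, does not reach size $6s_L$ within $2P$ updates.

### 4.3 Accounts and their funding

The system has a *source* account, initially of mass $2P$ at $\bot$. It also has the following accounts, where $[a,b]$ denotes the interval of node $c$.

| Account | One for each | Opening balance | Location |
|---|---|---|---|
| link | level-$\ell$ block $u$ and its parent | $6\omega_\ell H4^\ell$ | port of $u$ |
| reservoir | node $c$ and level-$c$ block $u$ | $R_c=20r_c4^c$ | port of $u$ |
| escrow | node $c$ and level-$b$ block $v$ | $60r_c4^b$ | port of $v$ |
| lane | long node $c$ and level-$(c-g)$ block $w$ | at most $33r_c4^{c-g}$ (see §4.5) | port of $w$ |

When a block dies, every account involving it is closed. The mass stays where it is, in a *waste* account. New blocks and new child–parent pairs receive new accounts.

**Lemma 4.** For $C$ large enough, there is $\tau\le\varepsilon/100$ with the following property. Suppose the system receives a *tax* of mass $\tau$ at each inserted key. Then it can give every account its opening balance on time, using at most $7L$ moves per insertion and initial mass at most $2n\tau+2P$.

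*Proof.* The *endowment* of a level-$\ell$ block consists of the opening balances of its reservoir, escrows and lanes. If $\ell<L$, it also includes two spare level-$\ell$ link balances.

Define $e_\ell$ so that $e_\ell4^\ell$ equals this endowment plus, if $\ell>0$, twelve level-$(\ell-1)$ link balances. By (2), $\sum_\ell e_\ell=O(LH)$. Thus $\tau=2\sum_\ell e_\ell/\sigma$ is at most $\varepsilon/100$ for large $C$.

Each initial block starts with its endowment at its port. This takes mass at most $4^L\sum_\ell e_\ell\le2n\tau$.

An inserted key pays $2e_\ell/\sigma$ into a fund belonging to its level-$\ell$ block. Payments made after the block's cut has been planned go to waste. A block receives at least $s_\ell$ insertions by planning time, so its fund then holds at least $2e_\ell4^\ell$. At that time it has at most twelve children.

Give the fund a target that puts one endowment at the port of each planned half, one link balance at the port of each current child, and any surplus at the block's port. Make seven moves toward this target at each of the next $s_\ell$ insertions into the block. The distance starts below $6s_\ell$ and grows by at most one per insertion. So the target is reached by the time of the split. Within an update, we process the levels in increasing order.

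It remains to check that each child–parent pair $(u,v)$ is funded. If $v$ is not initial and $u$ existed when $v$ was planned, the fund just described supplies the balance. Otherwise, at the birth of $u$, the block $v$ was either its parent or the already planned half of that parent containing $u$. The two spare balances of $u$ cover these two cases. ∎

For the key $x$ being inserted, let $p_\ell$ be the port of its level-$\ell$ block. Mass in transit is held in a temporary account. To *pass* an amount $y$ from one port to another means to hand over $y$ at the first and receive $y$ at the second. All amounts passed will be at most 3.

### 4.4 Links

**Lemma 5.** A link can always pass an amount $y\le3$ from $p_{\ell+1}$ to $p_\ell$, using at most $1+28\sigma/(H\omega_\ell)$ moves.

*Proof.* Let $h=\omega_\ell H4^\ell$. Divide the link's account into two halves of mass $3h$, and divide its uses into rounds of $h$ uses. The halves exchange roles after each round.

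One half starts the round entirely at $p_\ell$ and serves all uses by hand-overs. The other half makes $\lceil7s_{\ell+1}/h\rceil$ moves per use toward the target that has all its mass at $p_\ell$.

Both halves are supported in the parent block. By Lemma 3, the second half's initial distance plus all increases caused by insertions is at most $7s_{\ell+1}$. Once this distance is zero, it stays zero. So that half is ready for the next round. ∎

### 4.5 Lanes

Fix a long node $c$ with interval $[a,b]$, and a level-$(c-g)$ block $w$. Write $r=r_c$ and
$$N=4^{r-g},\qquad K=5N,\qquad q=r4^a,\qquad Q=qN=r4^{c-g},\qquad \rho=\lceil462\kappa\sigma H\rceil .$$
The lane has total mass $3q(2K+1)\le33Q$. Note that $K\le20n/\sigma\le n$ and $\log K\le2r$.

A *call* to the lane specifies the inserted key $x\in w$ and an amount $y\le3$. The lane either *refuses*, or *accepts* and passes $y$ from $p_{c-g}$ to $p_a$.

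Divide the lane's calls into *epochs* of $Q$ calls, the last possibly incomplete. At the first call of each epoch, restart the algorithm of Fact A with capacity $K$, an empty array and fresh random bits. This algorithm is only simulated. Its keys are called *markers*. Each marker is attached to a level-$a$ port in $w$. Markers are ordered by port and then by creation time.

A call is processed in three steps.

**Step 1: add markers.** Let $t(z)$ count the calls of this epoch with $p_a=z$, including refused calls and the current call. Insert markers, in left-to-right order of ports, until every current level-$a$ port $z$ in $w$ has $\max(1,\lceil t(z)/q\rceil)$ markers.

There are at most $3.5N$ such ports. So an epoch creates at most $3.5N+Q/q\le K$ markers.

**Step 2: compute the target.** For $z\in w$, let $j(z)$ be the simulated label of the first marker attached strictly after $z$. If there is none, let $j(z)=2K+1$. Take the distribution supported in $w$ whose cumulative function on $w$ is $\Gamma(z)=3q\,j(z)$. For each earlier accepted call of this epoch, add its amount at the port of $w$ and subtract it at that call's level-$a$ port. The result is the target.

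A port $z$ with $i$ markers receives at least $3qi\ge3t(z)$ from $\Gamma$. Hence the target is nonnegative, and it has at least $y$ at the current $p_a$.

**Step 3: work and answer.** Make $\rho$ moves toward the target. Accept if the distance is now zero, and refuse otherwise. The hand-overs of an accepted call are applied to both the account and its target.

**Lemma 6.** Fix the update sequence and the calls to the lanes of node $c$. There are independent random variables $Y_E\in[0,1]$, one for each epoch $E$ of each of these lanes, such that epoch $E$ has at most $QY_E$ refusals and $\mathbb E Y_E\le1/(6H)$.

*Proof.* Let $Z_E$ be the total cost of the simulated algorithm during $E$. The marker sequence does not depend on the lane's answers. So the $Z_E$ are independent, and Fact A gives $\mathbb EZ_E\le10\kappa rN$.

Consider the distance just after the epoch's first target is computed. This distance, plus all later increases caused by insertions into $w$, is at most $7s_{c-g}$. This bound holds whatever state the previous epoch left behind.

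At a later call, $\Gamma$ can change on a current level-$a$ block only if the first marker of the next level-$a$ block in $w$ is new or has been relabeled. It does not change on the last block. So target changes add at most $7s_aZ_E$ to the distance during the epoch.

Each refusal decreases the distance by $\rho$, and there are at most $Q$ calls. We may therefore take
$$Y_E=\min\left\{1,\frac{7s_{c-g}+7s_aZ_E}{\rho Q}\right\}.$$
Since $s_aN=s_{c-g}$ and $rs_{c-g}=\sigma Q$, we obtain $\mathbb EY_E\le77\kappa\sigma/\rho\le1/(6H)$. ∎

### 4.6 Routing by binary search

Write the balance of the reservoir of a level-$c$ block $u$ as $R_c-D_u$. Its *deficit* $D_u$ starts at zero. Put $y_d=2+d/H$.

The following procedure passes $y$ from $p_b$ to $p_a$. Here $[a,b]$ is a search-tree interval of depth $d$, and $y\le y_d$. If the interval is not a leaf, $c$ is its midpoint, and $u$ and $v$ are the blocks of $x$ at levels $c$ and $b$.

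**Send$(a,b,y)$:**

1. If $b=a+1$, use the link and stop.
2. If $D_u+y>R_c$, declare an *overflow*, use the $b-a$ links from $p_b$ to $p_a$, and stop.
3. Hand $y$ to the escrow of $(c,v)$ at $p_b$. Take $y$ from the reservoir of $u$ at $p_c$.
4. If $c$ is long, call its lane for the level-$(c-g)$ block of $x$, with amount $y$. A short node always accepts.
5. If the call is refused, run Send$(a,c,y)$ and stop.
6. Otherwise, pass $y$ from $p_c$ to $p_a$. A short node uses $r_c$ links. A long node uses $g$ links and then the lane.
7. Let $y'=\min(D_u,y_{d+1})$. Take $y'$ from the escrow at $p_b$, run Send$(c,b,y')$, and hand the delivered amount to the reservoir at $p_c$.

Each invocation makes at most one recursive call.

**Lemma 7.** Send$(0,L,2)$ is always feasible. Without an overflow it uses $O(\kappa\sigma H^2+g\sigma/H)$ moves. In all cases it uses $O(\kappa\sigma H^2+L\sigma/H)$ moves.

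*Proof.* Amounts at depth $d$ are at most $y_d\le3$. Step 2 keeps the reservoirs nonnegative.

We claim that between updates the escrow of $(c,v)$ holds at least $\sum D_u$, summed over the current level-$c$ blocks in $v$. At its birth, $v$ contains at most $3\cdot4^{b-c}$ such blocks, so the opening balance $3\cdot4^{b-c}R_c$ suffices. Steps 3 and 7 change the escrow and the sum equally. A split of $u$ can only decrease the sum. This proves the claim and shows that the withdrawal in step 7 is feasible.

There are at most $H$ lane calls, using $H\rho=O(\kappa\sigma H^2)$ moves in total. At most one link is used per level, which gives the unconditional bound.

Now suppose there is no overflow. By Lemma 5 and $\sigma/H\ge L$, the links at an accepting long node use $O((\sigma/H)\,g\sqrt{g/r_c})$ moves. Those at a short node use $O((\sigma/H)\,r_c)$ moves. At most one node is visited at each depth. By (1), both contributions are bounded by geometric series with sum $O(g\sigma/H)$. The final link adds $O(\sigma/H)$. ∎

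## 5. Overflows are unlikely

**Lemma 8.** Suppose Send$(0,L,2)$ is run at every insertion in a period. The probability of any overflow during that period is at most $e^{-\lambda}$.

*Proof.* Consider an ideal process that omits step 2 and allows reservoirs and escrows to become negative. It agrees with the real process until the first overflow. Since $y\le3$, it suffices to show that, with probability at least $1-e^{-\lambda}$, the ideal process satisfies $D_u\le17r_c4^c$ after every visit to every node $c$.

At a short node, the deficit is zero after every visit. So fix a long node $c$, of depth $d$.

**Independence.** The visits to a node, including their amounts, together with the random bits of its own lanes, determine its answers and deficits. They therefore determine the visits to its children. By induction on depth, the visits to $c$ depend only on the update sequence and the random bits of the proper ancestors of $c$. Condition on those bits. The calls to the lanes of $c$ are now fixed, and Lemma 6 applies.

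**Reduction to windows.** Consider the successive visits to $c$ with $x$ in a given level-$c$ block $u$. Let $D_i$ be the deficit after visit $i$, and let $\xi_i$ indicate a refusal. Since $y\le y_d=y_{d+1}-1/H\le3-1/H$,
$$D_i\le\max\{0,\;D_{i-1}+3\xi_i-1/H\}.$$
Call a set of consecutive visits to one block a *window*. By unrolling the recursion, it suffices that every window with $t$ visits and $X$ refusals satisfies
$$3X-t/H\le17r_c4^c.\tag{3}$$

**One window.** The block $u$ never contains more than $3.5\cdot4^g$ ports of level $c-g$. Each split creates one port and two blocks. So at most $7\cdot4^g$ different lanes are called during the life of $u$.

The calls of a window to one lane are consecutive calls of that lane. If there are $t'$ of them, they meet at most $t'/Q+2$ epochs. The window therefore meets a fixed set of
$$\nu\le t/Q+14\cdot4^g$$
epochs.

For each of these epochs, $\mathbb Ee^{Y_E}\le1+2\,\mathbb EY_E\le e^{1/(3H)}$. Independence and Markov's inequality give
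$$\Pr\left[\sum_EY_E>\frac{\nu}{3H}+4^g\right]\le e^{-4^g}.$$
Outside this event,
$$3X-\frac tH\le\frac{Q\nu-t}{H}+3Q4^g\le17Q4^g=17r_c4^c,$$
which is (3).

**Union bound.** A window at $c$ is determined by its first and last update, so there are at most $P^2$ windows. Remove the conditioning and sum over $c$. The failure probability is at most $LP^2e^{-4^g}\le n^3e^{-4^g}\le e^{-\lambda}$. ∎

## 6. Proof of Theorem 1

Divide the updates into periods of length $P$. System $j$ is *prepared* in period $j-1$, *active* in period $j$, and *dismantled* in period $j+1$. Mass belonging to neither a system nor the base account is kept in a *bank* at $\bot$. System 1 is installed for free before any key exists.

**Insertions.** Add the new key $x$ to the lists of all existing systems. The active system takes mass 2 from its source and runs Send$(0,L,2)$. It then carries this mass from $p_0$ to $x$, using at most $7\sigma$ moves.

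One unit goes to the base account. The active system and the system in preparation each receive the tax $\tau$, and the rest goes to the active system's waste. Both systems then perform the funding and splitting of Lemma 4.

**Deletions.** Hand the key's unit from the base account to the active system's waste.

**Preparation.** Create the system at the start of its preparation period, but only simulate its accounts. The simulation performs funding and splitting and makes no calls to Send.

Physically, keep all of this system's mass in one account. Its initial mass comes from the bank at $\bot$, and it receives the taxes at the inserted keys. Its target is the sum of the simulated accounts.

The distance starts below $9n$ and increases by at most $1+7L$ per update. So $1+7L+\lceil9n/P\rceil$ moves per update bring it to zero by the end of the period. Hand-overs then turn the simulated accounts into real ones.

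**Dismantling.** Merge the system's accounts and give them the target with all mass at $\bot$. Its list has at most $8n+3P\le9n$ items, so $1+\lceil9n/P\rceil$ moves per update suffice. At the end of the period, return the mass to the bank.

**The bank stays nonnegative.** A system starts with mass at most $2n\tau+2P$. From outside, it receives at most $P\tau$ during preparation and at most $P$ from deletions. Its mass therefore never exceeds $6\varepsilon n/100$. At most three systems exist at once, and the base account holds at most $n$. Their total is less than $m$.

**Cost.** All work outside Send takes $O(\sigma+L+\varepsilon^{-1})=O(\sigma)$ moves per update. By Lemmas 7 and 8, with probability at least $1-e^{-\lambda}$, every update in a given period costs
$$O(\kappa\sigma H^2+g\sigma/H)=O\!\left(\varepsilon^{-1}\log n\,\big(\kappa(\log\log n)^3+\log\lambda\big)\right).$$
In all cases, the same bound holds with $\log n$ in place of $\log\lambda$. Substituting $\kappa=O((\log\log n)^3)$ proves Theorem 1. ∎

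## 7. Proof of Theorem 2

We build an adaptive adversary that has so few possible input sequences that a union bound covers all of them. Notation in this section is independent of Sections 3–6. Put
$$k=\lfloor\lambda^{1/200}\rfloor,\qquad J=\left\lfloor\frac{\log n}{8\log k}\right\rfloor,\qquad \delta=\frac{4\varepsilon}{J}.$$
The hypotheses give $k\ge(\varepsilon^{-1}\log n)^9$ and $J\ge25$, and hence
$$4k^{-1/5}<\delta<1/4.$$
Suppose, for a contradiction, that $T\le c_1\varepsilon^{-1}\log n\log k$, where $c_1=\min(1,c_0/300)$. In particular, $T\le k$.

### Fixing the random bits

A *batch* is a sequence of keys inserted in increasing order into a single gap. Let $\mathcal F$ be the family of sequences of at most $n$ insertions that consist of $\lceil(1-\varepsilon/4)n\rceil$ increasing keys followed by at most $Jk$ batches.

A batch is specified by its size and its gap. Therefore
$$n|\mathcal F|\le n(n^2+1)^{Jk}=e^{O(k\log^2n)}<e^\lambda.$$
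By a union bound, some choice of random bits makes every update of every sequence in $\mathcal F$ cost at most $T$. Fix these bits. The algorithm is now deterministic.

### Forcing a denser run

A *run of length $N$* consists of $N+1$ consecutive keys. Its *spacing* is the difference between its last and first labels, divided by $N$. Spacing is always at least 1.

**Lemma 9.** Suppose there is a run of length $N$ and spacing at most $\alpha$, where $k^4$ divides $N$ and $1\le\alpha\le4$. Put $B=N/k^3$. Suppose every continuation by at most $k$ batches of size $B$ stays in $\mathcal F$. Then some such continuation produces a run of length $N/k^4$ and spacing at most $\alpha-\delta$.

*Proof.* Suppose not. Put $h=B/k$ and $\beta=\alpha-\delta$. Initially, and after each batch of every such continuation, all runs of length $h$ have spacing greater than $\beta$. At these times, two keys whose ranks differ by $t$ have labels differing by at least
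$$\beta h\lfloor t/h\rfloor\ge\beta(t-h).\tag{4}$$
We use this to construct a labeling algorithm that contradicts Fact B.

**Groups.** Let $A$ be the initial label of the first key of the given run. Call its first $2k^2B$ keys and its last $2k^2B+1$ keys *guards*. Divide the remaining keys into $G=k^3-4k^2$ *groups* of $B$ consecutive keys. To insert a new group between two groups, insert a batch of size $B$ there.

Inserting $k$ groups costs at most $kBT\le k^2B$. So some guard on each side never moves. All keys in groups therefore keep labels in $[A,A+\alpha N]$.

**Votes.** If $x$ has index $i\in\{0,\dots,B-1\}$ in its group, put
$$\varphi(x)=\operatorname{label}(x)-A+\beta(B-i),\qquad \operatorname{vote}(x)=\left\lceil\frac{\varphi(x)}{\beta(B-h)}\right\rceil .$$
Votes lie in $\{1,\dots,m'\}$, where
$$m'=\left\lceil\frac{(\alpha/\beta)k^3+1}{1-1/k}\right\rceil .$$
Let $x'$ have index $i'$ in a later group. Its rank exceeds that of $x$ by at least $B+i'-i$. By (4), $\varphi(x')-\varphi(x)\ge\beta(B-h)$. Thus every vote in a later group exceeds every vote in an earlier group.

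**Labeling the groups.** Give each group, initially or at its creation, a median of its votes as its label. After each batch, keep that label if it lies between the group's smallest and largest votes. Otherwise, reset it to a median. This is a valid deterministic online labeling of the groups in $m'$ slots.

At a reset, all votes of the group lie strictly on one side of the old label. That label was a median when it was set, so at least $B/2$ keys of the group have moved since then. Creating a group costs the original algorithm $B$ insertions. These charges are disjoint. Hence any $k$ group insertions cost the group algorithm at most
$$\frac2B\cdot kBT=2kT.$$

**Applying Fact B.** We have $k\le G$ and $G+k\le m'$. Also,
$$(1-\delta/\alpha)(1-O(1/k))\le G/m'\le1-\delta/\alpha .$$
So $\gamma=1-G/m'$ lies in $[\delta/4,2\delta]\subset(k^{-1/5},1/2]$. Fact B gives $2kT\ge c_0k\log^2k/(2\delta)$. Using $J\ge\log n/(16\log k)$, we obtain
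$$T\ge\frac{c_0J\log^2k}{16\varepsilon}\ge\frac{c_0}{256}\,\varepsilon^{-1}\log n\log k.$$
This contradicts the assumption on $T$. ∎

### Iterating

Let $N_j=k^{4(J-j)}$, so that $N_0\le\sqrt n$. After the initial increasing insertions, take as many consecutive runs of length $N_0$ as possible, with adjacent runs sharing an endpoint. Their total length is at least $(1-\varepsilon/2)n$, because $\varepsilon\ge n^{-1/2000}$. One of them therefore has spacing at most
$$\frac{1+\varepsilon}{1-\varepsilon/2}\le1+3\varepsilon.$$

Apply Lemma 9 repeatedly. After $j$ rounds there is a run of length $N_j$ and spacing at most $1+3\varepsilon-j\delta$. The existence of this run shows that the bound is at least 1, as the next application requires.

The $J$ rounds use at most $Jk$ batches and insert at most $\sum_jN_j/k^2\le\sqrt n$ keys. So all continuations considered belong to $\mathcal F$.

After $J$ rounds, some run has spacing at most $1+3\varepsilon-4\varepsilon<1$, which is impossible. Hence $T>c_1\varepsilon^{-1}\log n\log k$. Since $\log k=\Theta(\log\lambda)$, Theorem 2 follows. ∎
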